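# Optimal computational complexity of adaptive finite elements for the p-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<p<\infty$ and $d\ge2$, we construct a multilevel method that solves the piecewise linear finite element discretization of the $p$-Laplace equation to discretization accuracy in $O(N)$ operations, starting from a guess of the quality that nested iteration provides. It works on every bisection mesh with $N$ elements and needs no regularity or nondegeneracy of the solution. As a consequence, an adaptive finite element method for the $p$-Laplacian attains every achievable convergence rate with respect to the total number of arithmetic operations.

## 1. Introduction

### 1.1 Previous results

Heid and Wihler [20] proposed a general framework for interleaving nonlinear iteration with adaptive mesh refinement. The central question for such methods is whether they reach accuracy $\varepsilon$ with work proportional to the size of the best mesh for that accuracy.

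For strongly monotone, Lipschitz continuous problems with an energy, the answer is yes [18, 19, 21, 25]. Feischl and Niederkofler [17] recently proved the required quasi-orthogonality without an energy. These results exclude the basic degenerate equation

$$-\operatorname{div}(|\nabla u|^{p-2}\nabla u)=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$

For (1.1), Diening and Kreuzer [15] proved linear convergence of an adaptive method. Belenki, Diening and Kreuzer [4] proved optimal rates with respect to the *number of elements*. Both papers assume exact discrete solutions. The best results we know for computing those solutions are as follows.

- Relaxed Kačanov iterations converge at an algebraic rate when the relaxation is removed [3, 14].
- Subspace correction methods have sublinear global bounds [29]. Lee and Park [22] proved asymptotic linear convergence of a two-level method if the discrete gradient vanishes nowhere, with a constant depending on the discrete solution.
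- Loisel's barrier method takes $O(\sqrt N\log N)$ Newton steps [23]. His multigrid barrier method [24] takes $N\operatorname{polylog}N$ operations on quasi-uniform meshes, under smoothness and reverse Hölder hypotheses on the central path and given a nearly linear time linear solver.
- For the related graph problems there are randomized $N^{1+o(1)}$ algorithms [9].

We prove the bound $O(N)$ without hypotheses on the solution, and deduce optimal complexity of the adaptive method.

### 1.2 Setting

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain. Let $1<p<\infty$ and $0\neq f\in L^{p'}(\Omega)$. The solution $u$ of (1.1) minimizes

$$E(v)=\int_\Omega \tfrac1p|\nabla v|^p-fv$$

over $W_0^{1,p}(\Omega)$. Errors are measured in the usual quasi-norm distance

$$\mathbf d(v,w)=\|V(\nabla v)-V(\nabla w)\|_{L^2(\Omega)},\qquad V(\xi)=|\xi|^{(p-2)/2}\xi .$$

Fix a conforming simplicial mesh $\mathcal T_0$ satisfying the matching condition of [28]. Let $\mathbb T$ be the set of its conforming refinements by newest vertex bisection. For $\mathcal T\in\mathbb T$, let $X(\mathcal T)\subset W_0^{1,p}(\Omega)$ be the space of continuous piecewise affine functions, and let $u_{\mathcal T}$ minimize $E$ on it. For $v\in X(\mathcal T)$ put $\operatorname{gap}(v)=E(v)-E(u_{\mathcal T})$.

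With $h_T=|T|^{1/d}$ and $[\cdot]$ denoting jumps, define

$$J_T(v)^2=h_T\int_{\partial T\cap\Omega}|[V(\nabla v)]|^2,\qquad 
\eta_T(v)^2=J_T(v)^2+\int_T W\big(|\nabla v|^{p/2},(h_T|f|)^{p'/2}\big)^2 .$$

Here $W(x,y)=(x+y)^{1-2/p'}y^{2/p'}$ and $W(0,0)=0$. The last integrand is equivalent to $(|\nabla v|^{p-1}+h_T|f|)^{p'-2}h_T^2|f|^2$, so up to constants this is the estimator of [4, 15]. For $\mathcal U\subset\mathcal T$ write

$$\eta(\mathcal U,v)^2=\sum_{T\in\mathcal U}\eta_T(v)^2,\qquad J(v)^2=\sum_{T\in\mathcal T}J_T(v)^2,\qquad \eta(\mathcal T)=\eta(\mathcal T,u_{\mathcal T}).$$

We count exact real operations, including comparisons and powers. As usual, each element integral involving $f$ counts as $O(1)$ operations.

### 1.3 New results

**Theorem 1 (solver of linear cost).** There is a deterministic algorithm with the following property. Let $\mathcal T\in\mathbb T$ have $N$ elements. Given $U\in X(\mathcal T)$, $\delta\in(0,1)$ and $G>0$ with

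$$\operatorname{gap}(U)+J(U)^2\le G,$$

it computes $\widetilde U\in X(\mathcal T)$ with $\operatorname{gap}(\widetilde U)\le\delta G$ in at most $C\delta^{-\max\{2,p'\}}N$ operations. The constant $C$ depends only on $p$ and $\mathcal T_0$.

To our knowledge this is new even for uniform meshes in the plane.

**Adaptive algorithm.** Fix parameters $\theta,\delta,C_G$. Set $\mathcal T=\mathcal T_0$, $U=0$ and $\varepsilon_i=2^{-i}\eta(\mathcal T_0,0)$. Stage $i=1,2,\dots$ consists of the following loop.

1. Update $U$ by Theorem 1 with $G=C_G\varepsilon_i^2$.
2. If $\eta(\mathcal T,U)\le\varepsilon_i$, output $(\mathcal T_i,U_i)=(\mathcal T,U)$ and end the stage.
3. Choose $\mathcal M\subset\mathcal T$ of minimal cardinality with $\eta(\mathcal M,U)\ge\theta\,\eta(\mathcal T,U)$. Replace $\mathcal T$ by its coarsest conforming refinement that bisects all elements of $\mathcal M$, and return to step 1.

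The rate $s>0$ is *achievable* if

$$\mathbb A_s:=\sup_{n\ge1}\ n^s\min\{\eta(\mathcal T):\mathcal T\in\mathbb T,\ \#\mathcal T-\#\mathcal T_0<n\}<\infty .$$

By [4, 15], $\eta(\mathcal T)$ is equivalent to the error plus data oscillation, so this is the customary notion.

**Theorem 2 (optimal complexity).** There are $\theta_*\in(0,1)$ and $C_G$, depending only on $p$ and $\mathcal T_0$, such that the following holds for $0<\theta\le\theta_*$ and $0<\delta\le\delta_*(p,\mathcal T_0,\theta)$. Every stage terminates, and

$$\mathbf d(u,U_i)^2+E(U_i)-E(u)\le C\varepsilon_i^2 .$$

For every achievable rate $s$, both $\#\mathcal T_i$ and the total number of operations up to the end of stage $i$ are at most

$$C\,(\mathbb A_s/\varepsilon_i)^{1/s}.$$

The constants depend only on $p,\mathcal T_0,\theta,\delta,s$. The algorithm uses neither $s$ nor $\mathbb A_s$.

These are complexity results. The constants are large, and we make no claim about practical efficiency. The solver is a nonlinear multilevel descent method, so the theorems do not assert uniform contraction of the Kačanov or Newton iterations.

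### 1.4 The idea

Near $U$, the energy behaves like a quadratic form with weight $|\nabla U|^{p-2}$. Such weights need not satisfy uniform Poincaré inequalities, which blocks standard multigrid theory. Three observations remove the obstacle.

1. Accuracy far below the estimator is not needed. We may therefore regularize $|V(\nabla U)|$ by any function whose $L^2$ norm is of the size of the estimator.
2. The estimator controls the jumps of $|V(\nabla U)|$. If we coarsen by a factor $K$ and increase the regularization by about $K^{1/2}$, the weight is well behaved on all patches that the coarsening removes.
3. The weight equals $|V(\nabla U)|^{\pm2\gamma}$, where
$$\gamma=|1-2/p|<1 .$$
It therefore changes by about $K^\gamma$ from one level to the next. This requires about $K^\gamma$ visits to a problem that is $K$ times smaller, so the total cost is linear.

The recursion is modelled on algebraic multilevel iteration [2]. Solving a residual model up to a constant factor is the iterative refinement principle of [1]. Regularized weights are used in [14]. Lemma 3.1 is a version of the standard local multilevel decomposition, cf. [10]. Lemmas 3.2 and 3.3 were suggested by nonlinear approximation in $BV$ [11], and Lemma 4.3 uses the familiar maximal function argument for Carleson families. Section 6 follows [4, 7, 27].

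Throughout, $\lesssim$ and $\simeq$ hide constants depending only on $p$ and $\mathcal T_0$, unless stated otherwise. **They do not depend on the parameter $K$ until it is fixed in Section 5.3.**

## 2. Shifted powers

Put $q=\min\{p,2\}$ and $P=\max\{p,2\}$, so that $q'=\max\{2,p'\}$. For $a,t\ge0$ let

$$\varphi_a(t)=\int_0^t\max\{a,\sigma\}^{p-2}\sigma\,d\sigma .$$

This function is convex. Its conjugate $\varphi_a^*$ has the same form, with exponent $p'$ and shift $a^{p-1}$. Directly from the definition,

$$\varphi_a(t)\simeq(a+t)^{p-2}t^2\simeq
\begin{cases}\max\{a^{p-2}t^2,t^p\},&p\ge2,\\ \min\{a^{p-2}t^2,t^p\},&p<2,\end{cases}\tag{2.1}$$

$$\lambda^P\varphi_a(t)\le\varphi_a(\lambda t)\le\lambda^q\varphi_a(t)\quad(0\le\lambda\le1),\qquad t\varphi_a'(t)\le P\varphi_a(t),\tag{2.2}$$

$$\varphi_a(t)\le\max\{a/b,b/a\}^{|p-2|}\varphi_b(t)\quad(a,b>0).\tag{2.3}$$

Moreover, $\varphi_a(t)$ is nondecreasing in $a$ for $p\ge2$ and nonincreasing in $a$ for $p<2$.

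We also have the change of shift

$$\varphi_a(t)\lesssim\varphi_b(t)+|a^{p/2}-b^{p/2}|^2 .\tag{2.4}$$

Indeed, $\varphi_a(t)\simeq\varphi_b(t)$ if $t\ge\max\{a,b\}$ or if $a$ and $b$ differ by a factor of at most two. Otherwise $\varphi_a(t)\lesssim\max\{a,b\}^p\lesssim|a^{p/2}-b^{p/2}|^2$.

We use the following standard equivalences [13, 15], uniform in $a\ge0$ and $\xi,\zeta\in\mathbb R^d$. With $\mathsf A(\xi)=|\xi|^{p-2}\xi$,

$$\varphi_a(|\xi+\zeta|)-\varphi_a(|\xi|)-\max\{a,|\xi|\}^{p-2}\xi\cdot\zeta\simeq\varphi_{a+|\xi|}(|\zeta|),\tag{2.5}$$

$$|V(\xi)-V(\zeta)|^2\simeq\varphi_{|\xi|}(|\xi-\zeta|)\simeq\varphi^*_{|\xi|}(|\mathsf A(\xi)-\mathsf A(\zeta)|).\tag{2.6}$$

For $v\in X(\mathcal T)$ they give

$$\operatorname{gap}(v)\simeq\mathbf d(v,u_{\mathcal T})^2\simeq\int_\Omega\varphi_{|\nabla v|}(|\nabla(u_{\mathcal T}-v)|).\tag{2.7}$$

The same holds with $W_0^{1,p}(\Omega)$ and $u$ in place of $X(\mathcal T)$ and $u_{\mathcal T}$.

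Finally, $|\partial_xW|\le1$ and $V(\nabla v)$ is piecewise constant. Hence, for $v,w\in X(\mathcal T)$ and $\mathcal U\subset\mathcal T$,

$$|J(v)-J(w)|+|\eta(\mathcal U,v)-\eta(\mathcal U,w)|\le C_{\rm st}\,\mathbf d(v,w).\tag{2.8}$$

## 3. A hierarchy determined by the mesh

We use three standard facts about bisection [5, 8, 28].

- **(B1)** The simplices are uniformly shape regular, and bisection halves volumes. All simplices of generation $k$ together form a conforming mesh.
- **(B2)** Any $\mathcal T,\mathcal T'\in\mathbb T$ have a common refinement with at most $\#\mathcal T+\#\mathcal T'-\#\mathcal T_0$ elements.
- **(B3)** After any sequence of refinements starting from $\mathcal T_0$, the number $\#\mathcal T-\#\mathcal T_0$ is $\lesssim$ the total number of marked elements. Each refinement costs $O(1)$ operations per element of the new mesh.

In Sections 3–5, fix $\mathcal T\in\mathbb T$ with $N$ elements and write $X=X(\mathcal T)$.

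### 3.1 Patches and multilevel functions

Let $\mathcal F$ be the forest consisting of the elements of $\mathcal T$ and all their ancestors. Then $\#\mathcal F\le2N$. Let $\mathcal T^k$ consist of the members of $\mathcal F$ of generation $k$ and the elements of $\mathcal T$ of lower generation.

The mesh $\mathcal T^k$ is conforming. To see this, it suffices to consider $T\in\mathcal T$ of generation less than $k$ and $Q\in\mathcal F$ of generation $k$. Since $T$ is a union of generation-$k$ simplices, $T\cap Q$ is a union of faces of $Q$. Since $Q$ is a union of elements of $\mathcal T$, the intersection is also a union of faces of $T$. Being convex, it is empty or a face of both.

For a root $Q$, set $\omega_Q=\Omega$. If $Q$ has generation $k\ge1$ and parent $\hat Q$, let $\omega_Q$ be the union of the elements of $\mathcal T^{k-1}$ that touch $\hat Q$. We write

$$\langle h\rangle_Q=|\omega_Q|^{-1}\int_{\omega_Q}h .$$

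Shape regularity and the Lipschitz property of $\Omega$ give the usual properties of patches:

- $\omega_Q$ is a face-connected union of $O(1)$ members of $\mathcal F$, each of volume $\simeq|Q|$.
- The patches of one generation have bounded overlap, and $Q\subset R$ implies $\omega_Q\subset\omega_R$.
- There is $c>0$ such that $\Omega\cap B(x,ch_Q)\subset\omega_Q$ for all $x\in Q$.
- The $L^1$ Poincaré inequality and the relative isoperimetric inequality hold uniformly on $\omega_Q$. So does the Friedrichs inequality for functions vanishing on $\partial\Omega$, if $Q$ is a root or $\hat Q$ touches $\partial\Omega$.

An *index* is a pair $\iota=(Q,x)$, where $Q\in\mathcal F$ and $x\notin\partial\Omega$ is a vertex of $Q$. If $Q$ has generation $k$, let $\psi_\iota$ be $h_Q$ times the hat function of $\mathcal T^k$ at $x$. Then $\psi_\iota\in X$ and $|\nabla\psi_\iota|\lesssim\mathbf 1_{\omega_Q}$.

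**Lemma 3.1.** Every $e\in X$ has a representation $e=\sum_\iota c_\iota\psi_\iota$ with $|c_{(Q,x)}|\lesssim\langle|\nabla e|\rangle_Q$.

*Proof.* Define $I_ke\in X(\mathcal T^k)$ by its nodal values. If the vertex $x$ lies on $\partial\Omega$ or in an element of $\mathcal T^k\cap\mathcal T$, use $e(x)$. Otherwise use the mean of $e$ over an element of $\mathcal T^k$ containing $x$. Put $I_{-1}e=0$. Since $I_ke=e$ for large $k$, we have $e=\sum_k(I_k-I_{k-1})e$.

A vertex of $\mathcal T^k$ that lies in no element of generation $k$ lies in an element of $\mathcal T^k\cap\mathcal T^{k-1}\cap\mathcal T$. There $I_ke=I_{k-1}e=e$, so it contributes nothing.

Assign each remaining interior vertex $x$ to one index $(Q,x)$ of generation $k$. The value $I_ke(x)$ and the values of $I_{k-1}e$ at the vertices of $\hat Q$ differ from $\langle e\rangle_Q$ by $\lesssim h_Q\langle|\nabla e|\rangle_Q$. For means, and for point values on elements where $e$ is affine, this follows from Poincaré's inequality. For boundary values, and for $I_{-1}e=0$, it follows from Friedrichs' inequality. Dividing $(I_ke-I_{k-1}e)(x)$ by $h_Q$ gives the bound. ∎

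### 3.2 Levels

Fix $\alpha\in(0,\frac12]$ such that

$$\gamma(1+2\alpha)<1.\tag{3.1}$$

Put $\mu=2/(1+\alpha)$ and $\nu=2/(1+\alpha/4)$. Then $\max\{1,2\gamma\}<\mu<\nu<2$.

We sort patches by a weighted count of their elements, which discounts very small ones:

$$n_Q=\sum_{T\in\mathcal T,\ T\subset\omega_Q}\Big(\frac{|T|}{|\omega_Q|}\Big)^{\alpha/4}\ \ge1 .$$

For $K\ge3$ and $j\ge0$ set

$$\mathcal B_j=\{Q\in\mathcal F:n_Q\ge K^j\},\qquad\mathcal C_j=\mathcal B_j\setminus\mathcal B_{j+1},\qquad L=\log K,$$

$$Z_j=\operatorname{span}\{\psi_{(Q,x)}:Q\in\mathcal B_j\}.$$

Thus $\mathcal B_0=\mathcal F$ and $X=Z_0\supset Z_1\supset\cdots$.

**Lemma 3.2.** We have $\#\mathcal B_j\lesssim NK^{-j}$. For every measurable $h\ge0$,

$$\sum_{Q\in\mathcal C_j}|Q|\inf_Qh\lesssim L\int_\Omega h.\tag{3.2}$$

*Proof.* An element $T$ lies in $O(1)$ patches of each generation $k$. These have volume $\simeq2^{-k}$ and at least $|T|$. Summing a geometric series gives $\sum_Qn_Q\lesssim N$, which proves the first claim.

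Fix $R\in\mathcal C_j$, and let $\ell_i$ be the number of its descendants in $\mathcal C_j$ that are $i$ generations younger. Sum $n_Q$ over these descendants. Bounded overlap and $\omega_Q\subset\omega_R$ give

$$\ell_iK^j\lesssim2^{i\alpha/4}n_R\le2^{i/2}K^{j+1}.$$

They therefore occupy a fraction $\lesssim\min\{1,K2^{-i/2}\}$ of $R$. Summing over $i$ yields

$$\sum_{Q\in\mathcal C_j,\,Q\subset R}|Q|\lesssim L|R|.$$

Apply this to the maximal members of $\{Q\in\mathcal C_j:\inf_Qh>t\}$ and integrate over $t>0$. ∎

**Lemma 3.3.** Let $m$ and $g$ be piecewise constant on $\mathcal T$, with $g_T\ge\sum_{T'}|m_T-m_{T'}|$, where $T'$ runs over the face neighbours of $T$. If $\bar m$ is a median of $m$ on $\omega_Q$, then

$$\langle|m-\bar m|^\mu\rangle_Q^{1/\mu}\lesssim n_Q^{1/2+\alpha}\langle g^\nu\rangle_Q^{1/\nu}.$$

*Proof.* Put $x_T=|T|/|\omega_Q|$. Let $Y\subset\omega_Q$ be a union of elements with $|Y|\le|\omega_Q|/2$. Let $\partial Y$ denote the set of elements in $Y$ that have a face neighbour in $\omega_Q\setminus Y$. The relative isoperimetric inequality and $2(d-1)/d\ge1$ give

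$$\langle\mathbf 1_Y\rangle_Q^{(d-1)/d}\lesssim\sum_{T\in\partial Y}x_T^{(d-1)/d}\le\Big(\sum_{T\in\partial Y}x_T^{1/2}\Big)^{2(d-1)/d}.$$

Write $x^{1/2}=(x^{1/2+\alpha/4})^{1/(1+\alpha)}(x^{1/4})^{\alpha/(1+\alpha)}$. Hölder's inequality and $\sum_Tx_T^{1/4}\le n_Q$ then yield

$$\langle\mathbf 1_Y\rangle_Q^{1/\mu}\lesssim\Big(\sum_{T\in\partial Y}x_T^{1/2}\Big)^{1+\alpha}\le n_Q^\alpha\sum_{T\in\partial Y}x_T^{1/2+\alpha/4}.$$

Within $\omega_Q$, take $Y_t=\{m>t\}$ for $t>\bar m$ and $Y_t=\{m<t\}$ for $t<\bar m$. Then $|m-\bar m|=\int_{\mathbb R}\mathbf 1_{Y_t}\,dt$, and the set of $t$ with $T\in\partial Y_t$ has measure at most $g_T$. Minkowski's inequality gives

$$\langle|m-\bar m|^\mu\rangle_Q^{1/\mu}\lesssim n_Q^\alpha\sum_{T\subset\omega_Q}x_T^{1/2+\alpha/4}g_T=n_Q^\alpha\sum_{T\subset\omega_Q}\big(x_T^{1/\nu}g_T\big)\,x_T^{\alpha/8}.$$

By Hölder's inequality and $\nu'>2$, the last sum is at most $\langle g^\nu\rangle_Q^{1/\nu}n_Q^{1/2}$. ∎

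## 4. Regularized models

In this section and in Sections 5.1–5.3, $U\in X$ satisfies $J(U)\lesssim1$. Define piecewise constant functions by

$$m=|\nabla U|^{p/2},\qquad g_T=1+\sum_{T'}|m_T-m_{T'}|,\qquad\kappa_T=\max_{Q\in\mathcal F:\ T\subset\omega_Q}\langle g^\nu\rangle_Q^{1/\nu},$$

where $T'$ again runs over face neighbours. Since $m=|V(\nabla U)|$, we have $\|g\|_{L^2}\lesssim1+J(U)\lesssim1$. Let $\mathsf M$ be the Hardy–Littlewood maximal operator, with functions extended by zero outside $\Omega$.

**Lemma 4.1.** We have $\|\kappa\|_{L^2}\lesssim1$, and $\langle\kappa^\mu\rangle_Q^{1/\mu}\lesssim\inf_{\omega_Q}\kappa$ for all $Q\in\mathcal F$.

*Proof.* We first show that $\kappa^\nu\simeq\mathsf M(g^\nu)$ almost everywhere in $\Omega$. The bound $\kappa^\nu\lesssim\mathsf M(g^\nu)$ is clear.

For the converse, let $x$ be interior to $T\in\mathcal T$, consider $B(x,r)$, and fix a sufficiently small $c>0$. If $r\ge ch_T$, let $Q\supset T$ be the smallest member of $\mathcal F$ with $ch_Q\ge r$, or the root if there is none. Then $\Omega\cap B(x,r)\subset\omega_Q$ and $|\omega_Q|\lesssim r^d$. If $r<ch_T$, the ball meets only elements touching $T$, and on these $g^\nu\lesssim\langle g^\nu\rangle_T$. In both cases the mean of $g^\nu$ over the ball is $\lesssim\kappa_T^\nu$.

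The first claim now follows from the boundedness of $\mathsf M$ on $L^{2/\nu}$. For the second, use the Coifman–Rochberg theorem [12]: for $h\in L^1(\mathbb R^d)$ and $0<\beta<1$, the mean of $(\mathsf Mh)^\beta$ over any ball is at most $C(d,\beta)$ times its essential infimum there. Apply it with $\beta=\mu/\nu$ on a ball containing $\omega_Q$ and of comparable volume. ∎

The regularization increases on coarser levels. Set $\Lambda=K^{1/2+\alpha}$ and

$$m_j=m+\Lambda^j\kappa,\qquad a_j=m_j^{2/p},\qquad a_{j,Q}=\langle m_j\rangle_Q^{2/p},\qquad\Phi_j(z)=\int_\Omega\varphi_{a_j}(|\nabla z|).$$

Let $D=\Lambda^\gamma$. Since $m_j\le m_{j+1}\le\Lambda m_j$, the weights $a_j^{p-2}$ and $a_{j+1}^{p-2}$ differ by a factor of at most $D^2$. Put $\chi=1/D$ if $p\ge2$, and $\chi=1$ if $p<2$. By (2.2), (2.3) and monotonicity in the shift,

$$\Phi_{j+1}(\chi z)\le\Phi_j(z).\tag{4.1}$$

**Lemma 4.2.** If $Q\notin\mathcal B_j$, then $\varrho=\max\{m_j/\langle m_j\rangle_Q,\ \langle m_j\rangle_Q/m_j\}$ satisfies $\langle\varrho^\mu\rangle_Q\lesssim1$.

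*Proof.* We have $n_Q^{1/2+\alpha}\le\Lambda^j$ and $\langle g^\nu\rangle_Q^{1/\nu}\le\inf_{\omega_Q}\kappa$. Lemmas 3.3 and 4.1 therefore give

$$\big\langle|m_j-\langle m_j\rangle_Q|^\mu\big\rangle_Q^{1/\mu}\le2\langle|m_j-\bar m|^\mu\rangle_Q^{1/\mu}\lesssim\Lambda^j\inf_{\omega_Q}\kappa\le\inf_{\omega_Q}m_j .$$

Now use $\varrho\le1+|m_j-\langle m_j\rangle_Q|/\inf_{\omega_Q}m_j$. ∎

### 4.1 A diagonal model for the removed functions

For a coefficient vector $c$ indexed by the pairs $\iota=(Q,x)$ with $Q\in\mathcal C_j$, define

$$S_jc=\sum_\iota c_\iota\psi_\iota,\qquad\Psi_j(c)=\sum_{\iota=(Q,x)}|Q|\,\varphi_{a_{j+1,Q}}(|c_\iota|).$$

**Lemma 4.3.** For all measurable $h\ge0$ and all $c$,

$$\sum_{Q\in\mathcal C_j}|Q|\,\varphi_{a_{j+1,Q}}(\langle h\rangle_Q)\lesssim L\int_\Omega\varphi_{a_{j+1}}(h),\tag{4.2}$$

$$\Phi_{j+1}(S_jc)\lesssim L^{P-1}\Psi_j(c).\tag{4.3}$$

*Proof.* Write $a=a_{j+1}$, $a_Q=a_{j+1,Q}$, $w=a^{p-2}$ and $w_Q=a_Q^{p-2}$. If $p\ge2$, put $h_1=h_2=h$. If $p<2$, put $h_1=h\mathbf 1_{\{h\le a\}}$ and $h_2=h-h_1$. In both cases (2.1) gives

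$$wh_1^2+h_2^p\lesssim\varphi_a(h),\qquad\varphi_{a_Q}(\langle h\rangle_Q)\lesssim w_Q\langle h_1\rangle_Q^2+\langle h_2\rangle_Q^p .$$

Choose $\beta>2$ with $\beta\gamma\le\mu$. For $Q\in\mathcal C_j$, Lemma 4.2 applies on level $j+1$, and $(w_Q/w)^{\pm1}\le\varrho^{2\gamma}$ on $\omega_Q$. By Hölder's inequality,

$$w_Q^{1/2}\langle h_1\rangle_Q\le\langle\varrho^\gamma w^{1/2}h_1\rangle_Q\lesssim\langle(w^{1/2}h_1)^{\beta'}\rangle_Q^{1/\beta'}.$$

Consequently,

$$\varphi_{a_Q}(\langle h\rangle_Q)\lesssim\inf_Q\Big[\big(\mathsf M((w^{1/2}h_1)^{\beta'})\big)^{2/\beta'}+(\mathsf Mh_2)^p\Big].$$

Now (4.2) follows from (3.2) and the boundedness of $\mathsf M$ on $L^{2/\beta'}$ and $L^p$. The same proof, with $p'$, $a^{p-1}$ and $1/w$ in place of $p$, $a$ and $w$, gives (4.2) for the conjugate functions.

For (4.3), let $z=S_jc$ and $h=\varphi_a'(|\nabla z|)$. For every $B\ge1$, Young's inequality and the conjugate version of (4.2) give

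$$\Phi_{j+1}(z)+\int_\Omega\varphi_a^*(h)=\int_\Omega h|\nabla z|\le C\sum_{\iota=(Q,x)}|Q||c_\iota|\langle h\rangle_Q\le\frac CB\Psi_j(Bc)+\frac{C'L}B\int_\Omega\varphi_a^*(h).$$

Take $B=\max\{1,C'L\}$ and use $\Psi_j(Bc)\le B^P\Psi_j(c)$. ∎

### 4.2 Evaluating the coarse models

We store a function in $Z_j$ by coefficients with respect to the $\psi_{(Q,x)}$, $Q\in\mathcal B_j$. We store a linear functional on $Z_j$ by its values on these functions. Linear independence is not needed.

**Lemma 4.4.** For each $j$ with $\mathcal B_j\ne\emptyset$, there is a positive piecewise constant function $\bar a_j$ such that $F_j(z)=\int_\Omega\varphi_{\bar a_j}(|\nabla z|)$ satisfies

$$C_1^{-1}\Phi_j(z)\le F_j(z)\le C_1\Phi_j(z)\qquad(z\in Z_j),$$

with $1\le C_1\lesssim1$. After a setup costing $O(N)$ operations for all levels together, the derivative $F_j'(z)\in Z_j'$ can be computed in $O(\#\mathcal B_j)$ operations.

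*Proof. Cells.* Start with the roots, the members $Q$ of $\mathcal B_j$, and, for each such $Q$ of generation $k$, the elements of $\mathcal T^k$ touching $Q$. Close this set under least common ancestors within each tree, which at most doubles its size. Call the result $\mathcal S_j^0$. Add the children in $\mathcal F$ of its members to obtain $\mathcal S_j$. Then $\#\mathcal S_j\lesssim\#\mathcal B_j$.

For $R\in\mathcal S_j$, let the cell $Y_R$ be $R$ minus all members of $\mathcal S_j$ strictly contained in $R$. The cells partition $\Omega$ up to null sets, and $\nabla z$ is constant on each cell for $z\in Z_j$. There are three cases.

- If $R\in\mathcal T$, then $Y_R=R$. Put $\bar a_j=a_j$ there.
- If $R\in\mathcal S_j^0\setminus\mathcal T$, then $Y_R$ is a null set.
- Otherwise $R\notin\mathcal S_j^0$. Every member of $\mathcal S_j$ strictly inside $R$ lies in a member of $\mathcal S_j^0$ inside $R$. By closure under least common ancestors, all of these lie in one child of $R$. Hence $|Y_R|\ge|R|/2$. Put $\bar a_j=a_{j,R}$ on $Y_R$.

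*Equivalence.* In the third case $R\notin\mathcal B_j$. By Lemma 4.2, the mean of $\varrho^{2\gamma}$ over $Y_R$ is $\lesssim1$. By Jensen's inequality, the mean of $\varrho^{-2\gamma}$ is $\gtrsim1$. Thus (2.3) gives

$$\int_{Y_R}\varphi_{a_j}(t)\simeq|Y_R|\,\varphi_{a_{j,R}}(t)$$

for every constant $t\ge0$. Summing over cells proves the equivalence.

*Evaluation.* Order $\mathcal S_j$ by inclusion. Each $\nabla\psi_\iota$ is a sum of $O(1)$ terms $\xi\mathbf 1_R$ with $\xi\in\mathbb R^d$ and $R\in\mathcal S_j$. One top-down summation therefore gives $\nabla z$ on all cells. One bottom-up summation gives the integrals of $\max\{\bar a_j,|\nabla z|\}^{p-2}\nabla z$ over all $R\in\mathcal S_j$. Each value $F_j'(z)\psi_\iota$ is a combination of $O(1)$ of these integrals.

*Setup.* The elements of $\mathcal T^k$ touching a generation-$k$ simplex are found in $O(1)$ operations from the corresponding list for its parent. Subtree sums give all $n_Q$, $\langle g^\nu\rangle_Q$ and $\langle m\rangle_Q$.

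To obtain $\kappa$, attach $\langle g^\nu\rangle_Q^{1/\nu}$ to the $O(1)$ simplices forming $\omega_Q$ and take maxima from the roots downwards. Further subtree sums give all $\langle\kappa\rangle_Q$. After that, any $a_{j,Q}$ costs $O(1)$ operations.

Finally, $\mathcal S_{j+1}^0\subset\mathcal S_j^0$, so $\mathcal S_{j+1}$ and its ordering are extracted from $\mathcal S_j$ in $O(\#\mathcal S_j)$ operations. By Lemma 3.2 the total is $O(N)$. ∎

## 5. The solver

### 5.1 Comparison functions

Let $M=C_2L^P$, where $C_2\ge1$ is a sufficiently large constant independent of $K$.

**Lemma 5.1.** Let $e\in X$ with $\Phi_0(e)\le1$. There are functions $e_j\in Z_j$ and coefficient vectors $c^j$, with $e_0=e$, such that

$$\frac\chi Me_j=S_jc^j+e_{j+1},\qquad\Phi_j(e_j)\le1,\qquad\Psi_j(c^j)\le1 .$$

*Proof.* Take the coefficients $c_\iota$ from Lemma 3.1 and put

$$e_j=(\chi/M)^j\sum_{\iota=(Q,x),\,Q\in\mathcal B_j}c_\iota\psi_\iota,\qquad c^j=(\chi/M)^{j+1}(c_{(Q,x)})_{Q\in\mathcal C_j}.$$

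The identity is immediate. By (4.1), $\Phi_{j+1}(\chi^{j+1}e)\le1$. Applying (4.2) to $h=\chi^{j+1}|\nabla e|$ gives

$$\Psi_j(Mc^j)\le\Psi_j(M^{j+1}c^j)\lesssim L.$$

Hence $\Phi_{j+1}(MS_jc^j)\lesssim L^P$ by (4.3).

Suppose inductively that $\Phi_j(e_j)\le1$. Since $Me_{j+1}=\chi e_j-MS_jc^j$, (4.1) gives $\Phi_{j+1}(Me_{j+1})\lesssim L^P$. For large $C_2$, convexity yields $\Psi_j(c^j)\le1$ and $\Phi_{j+1}(e_{j+1})\le1$. ∎

These functions occur only in the analysis.

### 5.2 The recursion

Set

$$A=C_1+P,\qquad B=\frac{2AM}\chi,\qquad H=2AM^2,\qquad\tau=\frac{c_0}{D^2H^{q'}},$$

where $c_0\in(0,1]$ is a sufficiently small constant independent of $K$.

**Procedure $\mathrm{DESC}_j(r)$**, for $r\in Z_j'$. If $\mathcal B_j=\emptyset$, return $0$. Otherwise set $w=0$ and repeat the following steps while $r(w)<1$.

1. Compute $\rho=r-F_j'(w)$.
2. Let $c^*$ maximize $B\rho(S_jc)-\Psi_j(c)$, and put
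$$y_1=\frac{S_jc^*}{\max\{1,B\rho(S_jc^*)\}}.$$
3. Compute $y_2=\mathrm{DESC}_{j+1}(B\rho|_{Z_{j+1}})$.
4. Let $y$ be whichever of $By_1$ and $By_2$ gives the larger value of $\rho$. If $\rho(y)<1$, return $0$.
5. Replace $w$ by $w+\tau y$.

When the loop ends, return $w$.

Step 2 is explicit: for $\iota=(Q,x)$,

$$c_\iota^*=\operatorname{sign}\rho(\psi_\iota)\cdot(\varphi^*_{a_{j+1,Q}})'\big(B|\rho(\psi_\iota)|/|Q|\big).$$

**Proposition 5.2.**

**(a)** The loop is executed at most $2/\tau+1$ times. The output $z$ is either $0$ or satisfies $r(z)\ge1$ and $\Phi_j(z)\le2^PC_1$.

**(b)** If $r(e_j)\ge A$ for some $e$ as in Lemma 5.1, then the output is nonzero.

*Proof.* We use downward induction on $j$. If $\mathcal B_j=\emptyset$, then $e_j=0$ and both claims are trivial. Assume the claims on level $j+1$.

*Size of the direction.* Comparison with $c=0$ gives $\Psi_j(c^*)\le B\rho(S_jc^*)$. By convexity, $y_1=S_jc$ for some $c$ with $\Psi_j(c)\le1$. Thus $\Phi_{j+1}(y_1)\lesssim L^{P-1}$. By induction, $\Phi_{j+1}(y_2)\le2^PC_1$. For large $C_2$, both quantities are at most $M$. Therefore

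$$y=\frac H\chi\,\hat y,\qquad\hat y\in Z_j,\quad\Phi_{j+1}(\hat y)\le1 .$$

*Curvature.* We claim that every $v\in Z_j$ with $F_j(v)\le1$ satisfies

$$F_j(v+\tau y)-F_j(v)-\tau F_j'(v)y\le\tau/2.\tag{5.1}$$

By (2.5), the left side is $\lesssim\Gamma:=\int_\Omega\varphi_{\bar a_j+|\nabla v|}(\tau|\nabla y|)$. Note that $\tau HD\le1$.

If $p\ge2$, then $y=HD\hat y$ and $F_j(\hat y)\lesssim\Phi_j(\hat y)\le\Phi_{j+1}(\hat y)\le1$. By (2.1) and Young's inequality, $\varphi_{a+b}(t)\lesssim\varphi_a(t)+\varphi_a(b)$. Hence

$$\Gamma\lesssim(\tau HD)^2\big(F_j(\hat y)+F_j(v)\big)\lesssim(\tau HD)^2 .$$

If $p<2$, then $y=H\hat y$. Monotonicity in the shift, (2.1) and $a_j^{p-2}\le D^2a_{j+1}^{p-2}$ give

$$\Gamma\le F_j(\tau H\hat y)\lesssim\Phi_j(\tau H\hat y)\lesssim\max\{(\tau HD)^2,(\tau H)^p\}\,\Phi_{j+1}(\hat y).$$

In both cases,

$$\Gamma\lesssim(\tau HD)^2+(\tau H)^q\le(c_0+c_0^{q-1})\tau .$$

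This proves (5.1) for small $c_0$.

*Proof of (a).* Initially $r(w)-F_j(w)=0$. As long as this quantity is nonnegative, every pass begins with $F_j(w)\le r(w)<1$. By (5.1), step 5 then increases it by at least $\tau\rho(y)-\tau/2\ge\tau/2$. So it stays nonnegative, and $r(w)\ge n\tau/2$ after $n$ completed passes. This bounds the number of passes.

Taking $v=0$ in (5.1) gives $F_j(\tau y)\le1$. The last update therefore satisfies

$$F_j(w+\tau y)\le2^{P-1}\big(F_j(w)+F_j(\tau y)\big)\le2^P,$$

and Lemma 4.4 gives the bound on $\Phi_j(z)$.

*Proof of (b).* In every pass, convexity and (2.2) give

$$F_j'(w)e_j\le F_j(e_j)-F_j(w)+F_j'(w)w\le C_1+P-1=A-1 .$$

Thus $\rho(e_j)\ge1$, and Lemma 5.1 yields

$$B\rho(S_jc^j)+B\rho(e_{j+1})\ge2A .$$

If $B\rho(e_{j+1})\ge A$, then $B\rho(y_2)\ge1$ by induction. Otherwise $B\rho(S_jc^j)-\Psi_j(c^j)\ge A-1\ge1$. Then $B\rho(S_jc^*)\ge1$, and so $B\rho(y_1)=1$. In either case step 4 does not return $0$. ∎

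### 5.3 Cost

The number of passes in one call is at most

$$2/\tau+1\lesssim K^{\gamma(1+2\alpha)}(\log K)^{2Pq'},$$

with a constant independent of $K$. By (3.1), we can **fix $K$**, depending only on $p$ and $\mathcal T_0$, so that $2/\tau+1\le K/2$.

One call of $\mathrm{DESC}_0$ then causes at most $(K/2)^{j+1}$ passes on level $j$. Apart from its recursive call, each pass costs $O(\#\mathcal B_j)=O(NK^{-j})$ operations. Including the setup, the total cost is

$$\lesssim N+\sum_{j\ge0}(K/2)^{j+1}NK^{-j}\lesssim N.\tag{5.2}$$

### 5.4 Proof of Theorem 1

Replacing $(U,f)$ by $(G^{-1/p}U,G^{-1/p'}f)$ divides both $\operatorname{gap}(U)$ and $J(U)^2$ by $G$. We may therefore assume $G=1$.

We describe an iteration that decreases the energy. All iterates then have gap at most $1$. By (2.7) and (2.8), they all satisfy $J(U)\lesssim1$, so Section 4 applies to each of them with uniform constants.

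Let $U$ be the current iterate and $r=-E'(U)$. Since $a_0^{p/2}-|\nabla U|^{p/2}=\kappa$, formulas (2.4) and (2.7) and Lemma 4.1 give

$$\Phi_0(u_{\mathcal T}-U)\lesssim\operatorname{gap}(U)+\|\kappa\|_{L^2}^2\lesssim1 .$$

Hence there is a constant $C_3\ge1$ such that $e=(u_{\mathcal T}-U)/C_3$ satisfies $\Phi_0(e)\le1$. By convexity of $E$, we have $r(e)\ge\operatorname{gap}(U)/C_3$.

Compute

$$z=\mathrm{DESC}_0(AC_3\,r/\delta).$$

If $z=0$, Proposition 5.2(b) shows that $\operatorname{gap}(U)<\delta$, and we stop. Otherwise Proposition 5.2(a) and (2.4) give

$$r(z)\ge\frac\delta{AC_3},\qquad\int_\Omega\varphi_{|\nabla U|}(|\nabla z|)\lesssim\Phi_0(z)+\|\kappa\|_{L^2}^2\lesssim1 .$$

By (2.5) and (2.2), for $0<t\le1$,

$$E(U+tz)\le E(U)-\frac{t\delta}{AC_3}+Ct^q .$$

Replace $U$ by $U+tz$, where $t=c\,\delta^{1/(q-1)}$ and $c$ is a small constant. The energy decreases by $\gtrsim\delta^{q'}$. The iteration therefore stops after $O(\delta^{-q'})$ steps, and each step costs $O(N)$ operations by (5.2). ∎

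## 6. Proof of Theorem 2

### 6.1 Properties of the estimator

The next lemma is essentially contained in [4, 15]. We include the proof for our form of the estimator.

**Lemma 6.1.** Let $\mathcal T'\in\mathbb T$ refine $\mathcal T$. For $v\in X(\mathcal T)$,

$$\eta(\mathcal T',v)^2\le\eta(\mathcal T,v)^2-(1-2^{-1/d})\,\eta(\mathcal T\setminus\mathcal T',v)^2.\tag{6.1}$$

There is a set $\mathcal R$ with $\mathcal T\setminus\mathcal T'\subset\mathcal R\subset\mathcal T$ and $\#\mathcal R\lesssim\#\mathcal T'-\#\mathcal T$ such that

$$\mathbf d(u_{\mathcal T'},u_{\mathcal T})\lesssim\eta(\mathcal R,u_{\mathcal T}).\tag{6.2}$$

Moreover,

$$\mathbf d(u,u_{\mathcal T})\lesssim\eta(\mathcal T),\qquad\eta(\mathcal T')\lesssim\eta(\mathcal T).\tag{6.3}$$

*Proof.* Bisection reduces $h_T$ by the factor $2^{-1/d}$, and $\nabla v$ has no jumps inside elements of $\mathcal T$. Also $W(x,\lambda y)\le\lambda^{\min\{1,2/p'\}}W(x,y)$ for $0<\lambda\le1$. This proves (6.1).

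Put $e=u_{\mathcal T'}-u_{\mathcal T}$ and $a=|\nabla u_{\mathcal T}|$. Let $N(T)$ be the union of the elements of $\mathcal T$ touching $T$, and let $\Pi$ be the Scott–Zhang projection onto $X(\mathcal T)$. The Orlicz approximation estimate of [16] and the standard $L^1$ trace estimate read

$$\int_T\varphi_{a_T}\Big(\frac{|e-\Pi e|}{h_T}\Big)\lesssim\int_{N(T)}\varphi_{a_T}(|\nabla e|),\qquad\int_{\partial T}|e-\Pi e|\lesssim\int_{N(T)}|\nabla e| .$$

The function $e-\Pi e$ vanishes outside the set $\mathcal R_1$ of elements that touch an element of $\mathcal T\setminus\mathcal T'$. Let $\mathcal R$ consist of the elements touching an element of $\mathcal R_1$.

Convexity and Galerkin orthogonality give $E(u_{\mathcal T})-E(u_{\mathcal T'})\le-E'(u_{\mathcal T})(e-\Pi e)$. Integrate by parts elementwise and apply Young's inequality for $\varphi_{a_T}$, using (2.6) for the flux jumps. For every $\lambda>0$ we obtain

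$$E(u_{\mathcal T})-E(u_{\mathcal T'})\le\sum_{T\in\mathcal R_1}\Big(C_\lambda\,\eta_T(u_{\mathcal T})^2+\lambda\int_{N(T)}\varphi_{a_T}(|\nabla e|)\Big).$$

By (2.4) and the face-connectedness of $N(T)$,

$$\int_{N(T)}\varphi_{a_T}(|\nabla e|)\lesssim\int_{N(T)}\varphi_a(|\nabla e|)+\sum_{T'\subset N(T)}J_{T'}(u_{\mathcal T})^2 .$$

For small $\lambda$, the first term is absorbed by (2.7). This proves (6.2).

The same argument with $e=u-u_{\mathcal T}$ gives the first bound in (6.3). The second follows from (2.8), (6.1) and (6.2). ∎

### 6.2 Analysis of the algorithm

**Step 1: every solve has linear cost.** Given $C_G$, choose $\delta_*$ so that, by (2.7), $\operatorname{gap}(U)\le\delta_*C_G\varepsilon_i^2$ implies

$$C_{\rm st}\,\mathbf d(U,u_{\mathcal T})\le\theta\varepsilon_i/2.\tag{6.4}$$

We show inductively that the hypothesis of Theorem 1 holds at every call, so that (6.4) holds afterwards.

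At the start of stage $i$ we have $\eta(\mathcal T)+\mathbf d(U,u_{\mathcal T})\lesssim\varepsilon_i$. For $i>1$, this follows from the exit test of the previous stage, (6.4) and (2.8). For $i=1$, it follows from (2.8) and

$$\mathbf d(0,u_{\mathcal T_0})^2=\|\nabla u_{\mathcal T_0}\|_{L^p}^p\lesssim\|f\|_{L^{p'}}^{p'}\simeq\varepsilon_0^2.\tag{6.5}$$

By (6.3), every mesh in stage $i$ has $\eta(\mathcal T)\lesssim\varepsilon_i$. After a refinement, (6.2) and the preceding instance of (6.4) show that the input again satisfies $\mathbf d(U,u_{\mathcal T})\lesssim\varepsilon_i$. Hence every input satisfies

$$\operatorname{gap}(U)+J(U)^2\lesssim\varepsilon_i^2,$$

with a constant independent of $C_G$, $\theta$ and $\delta$. We take this constant as $C_G$.

From now on, constants may depend on $\theta$, $\delta$ and $s$, except for $C_4$ below. Every solve costs $O(\#\mathcal T)$ operations. The asserted error bound for $U_i$ follows from (6.3), (6.4) and (2.7).

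**Step 2: each stage has boundedly many refinements.** Whenever step 3 of the algorithm is reached, $\eta(\mathcal T,U)>\varepsilon_i$. By (2.8) and (6.4),

$$|\eta(\mathcal U,U)-\eta(\mathcal U,u_{\mathcal T})|\le\tfrac\theta2\,\eta(\mathcal T,U)\qquad\text{for all }\mathcal U\subset\mathcal T.\tag{6.6}$$

It follows that $\eta(\mathcal T)\ge\eta(\mathcal T,U)/2>\varepsilon_i/2$ and $\eta(\mathcal M,u_{\mathcal T})\ge\frac\theta3\eta(\mathcal T)$.

Let $u_\ell$ and $\eta_\ell$, $\ell=1,2,\dots$, be the exact discrete solutions and their estimators on the successive meshes of the stage. By (6.1) and (2.8), there is $\sigma=\sigma(\theta,d)<1$ with

$$\eta_{\ell+1}\le\sigma\eta_\ell+C_{\rm st}\,\mathbf d(u_{\ell+1},u_\ell).$$

The energies telescope, so (2.7) and (6.3) give

$$\sum_\ell\mathbf d(u_{\ell+1},u_\ell)^2\lesssim E(u_1)-E(u)\lesssim\eta_1^2.$$

Therefore $\sum_\ell\eta_\ell^2\lesssim\eta_1^2\lesssim\varepsilon_i^2$. Each refinement contributes at least $\varepsilon_i^2/4$ to this sum, so the stage ends after $O(1)$ refinements.

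**Step 3: few elements are marked.** Consider a marking step in stage $i$. For any $c>0$, the definition of $\mathbb A_s$ provides a mesh $\mathcal T^*$ with

$$\eta(\mathcal T^*)\le c\,\varepsilon_i,\qquad\#\mathcal T^*-\#\mathcal T_0\le\big(\mathbb A_s/(c\,\varepsilon_i)\big)^{1/s}.$$

Let $\mathcal T'$ be the common refinement of $\mathcal T$ and $\mathcal T^*$ from (B2). For a small fixed $c$, (6.3) gives $\eta(\mathcal T')\le\varepsilon_i/4\le\eta(\mathcal T)/2$. By (2.8) and (6.2),

$$\eta(\mathcal T)\le\eta(\mathcal T\setminus\mathcal T',u_{\mathcal T})+\eta(\mathcal T')+C_{\rm st}\,\mathbf d(u_{\mathcal T'},u_{\mathcal T})\le C_4\,\eta(\mathcal R,u_{\mathcal T})+\tfrac12\eta(\mathcal T),$$

where $C_4\ge1$ depends only on $p$ and $\mathcal T_0$.

Set $\theta_*=1/(6C_4)$. Then (6.6) yields

$$\eta(\mathcal R,U)\ge\Big(\frac1{4C_4}-\frac\theta2\Big)\eta(\mathcal T,U)\ge\theta\,\eta(\mathcal T,U).$$

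By minimality of $\mathcal M$,

$$\#\mathcal M\le\#\mathcal R\lesssim\#\mathcal T^*-\#\mathcal T_0\lesssim(\mathbb A_s/\varepsilon_i)^{1/s}.$$

**Step 4: summation.** For each $\lambda>0$ we have $y^2\le C_\lambda W(x,y)^2+\lambda x^2$. Integrating this on $\mathcal T_0$, and using (6.5) with small $\lambda$, gives $\varepsilon_0\lesssim\eta(\mathcal T_0)\le\mathbb A_s$.

Steps 2 and 3 and (B3) now give

$$\#\mathcal T_i\lesssim\#\mathcal T_0+\sum_{k=1}^i(\mathbb A_s/\varepsilon_k)^{1/s}\lesssim(\mathbb A_s/\varepsilon_i)^{1/s}.$$

Solving, estimating and refining have linear cost, and so does minimal marking [26]. By Step 2, stage $k$ therefore costs $O(\#\mathcal T_k)$ operations. Summing the geometric series over $k\le i$ proves Theorem 2. ∎

The quasi-norm used throughout goes back to Barrett and Liu [6].
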